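\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4wide,hyperref}

\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}\newcommand{\F}{\mathbb F}\newcommand{\TT}{\mathbb T}
\newcommand{\bH}{\mathbf H}\newcommand{\bU}{\mathbf U}\newcommand{\bN}{\mathbf N}
\newcommand{\hU}{\widehat{\mathbf U}}
\newcommand{\sG}{\mathsf G}\newcommand{\sT}{\mathsf T}\newcommand{\sF}{\mathsf F}\newcommand{\sP}{\mathsf P}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\fM}{\mathfrak M}\newcommand{\fB}{\mathfrak B}\newcommand{\fZ}{\mathfrak Z}
\newcommand{\fT}{\mathfrak T}\newcommand{\fF}{\mathfrak F}\newcommand{\fL}{\mathfrak L}
\newcommand{\Hom}{\mathsf{Hom}}\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\hgt}{\mathsf{ht}}\newcommand{\ev}{\mathsf{ev}}\newcommand{\cl}{\mathsf{cl}}
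\newcommand{\hot}{\mathbin{\widehat\otimes}}

\newtheorem{thmintro}{Theorem}\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[McKay correspondence and quantum toroidal algebras]{McKay correspondence, K-theoretical Hall algebras and quantum toroidal algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y$ be the minimal resolution of a Kleinian singularity. We prove that the localized equivariant K-theoretical Hall algebra of all properly supported sheaves on $Y$, with no semistability condition, is a closed subalgebra of the completed quantum toroidal algebra of the same ADE type. It is a new half of that algebra: together with its opposite and the Cartan subalgebra, it gives a Poincar\'e--Birkhoff--Witt decomposition. The same holds for every heart obtained from the preprojective algebra of a loop-free quiver by an infinite reduced sequence of reflection functors. The main step identifies reflection functors with Lusztig's symmetries on subalgebras of the shuffle algebra defined by degree bounds. As applications, we extend the action of Hecke operators along curves to the whole quantum toroidal algebra, and we find among these operators a family satisfying Drinfeld's relations.
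\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a nontrivial finite group $G\subset\mathsf{SL}(2,\C)$, with affine McKay quiver $Q$ and minimal resolution $Y\to\C^2/G$. The derived McKay correspondence presents properly supported sheaves on $Y$ and finite-dimensional modules over the preprojective algebra $\Pi_Q$ as two hearts in one triangulated category. Each heart has its Hall algebras. Diaconescu, Porta and Sala \cite{DPS20} proved that the \emph{semistable} Hall algebras on the two sides agree. Guided by Cramer's theorem for hereditary categories \cite{Cra10}, they predicted that the \emph{whole} Hall algebras are two different halves of one quantum group.

They formulated this prediction for Yangians. The purpose of this paper is to prove it in K-theory, where the quantum group is the quantum toroidal algebra of Ginzburg, Kapranov and Vasserot \cite{GKV95}.

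\subsection{Hall algebras}

We work equivariantly for the diagonal torus centralizing $G$, which has rank two in type A and rank one otherwise, and we extend scalars to a field $\F$. Hall products carry the twist by a line bundle and a sign described in \S\ref{ss:hall}. Such a twist is needed already for quivers.

The K-theoretical Hall algebra $\bH$ of $\Pi_Q$ is the Drinfeld positive half of the quantum toroidal algebra \cite{Neg20,VV20,Neg21}. The latter, with trivial central charge in the loop direction, is the double
\[
\bU=\bH\otimes\bU^0\otimes\Omega(\bH)\ ,
\]
where $\bU^0$ is the loop Cartan subalgebra and $\Omega$ is the Chevalley anti-involution. Let $\hU$ be its usual degreewise completion, which acts on all highest weight modules.

The stack of properly supported sheaves on $Y$ of class $\gamma$ is in general not of finite type. Its Hall algebra \cite{PS22} is $\bH_Y=\bigoplus_\gamma\bH_{Y,\gamma}$, where $\bH_{Y,\gamma}$ is the inverse limit of the localized K-groups of the open substacks of finite type.

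\subsection{McKay correspondence}

Let $(\mathscr T,\mathscr F)$ be the torsion pair on properly supported sheaves whose tilt is the category of $\Pi_Q$-modules. Both parts define open substacks, of finite type in each class. Choose graded subspaces $\sT,\sF\subset\bH_Y$ which restrict isomorphically onto their K-groups.

\begin{thmintro}\label{thm:A}
There is a closed embedding of graded topological algebras
\[
\iota\colon\bH_Y\longrightarrow\hU\ .
\]
Multiplication gives isomorphisms $\sT\hot\sF\simeq\bH_Y$ and
\[
\iota(\sT)\hot\Omega\iota(\sF)\hot\bU^0\hot\iota(\sF)\hot\Omega\iota(\sT)\ \simeq\ \hU\ .
\]
The leading term of $\iota(c)$ belongs to $\bH$. Up to a sign, it agrees with $c$ under the McKay correspondence on the substack of sheaves in $\mathscr T$.
\end{thmintro}

The second isomorphism is the triangular decomposition of $\hU$ into $\bH_Y$, $\bU^0$ and the opposite of $\bH_Y$, written in normal order. The last assertion shows that $\iota$ extends the identifications of K-groups in \cite{DPS20}, because semistable sheaves of positive slope lie in $\mathscr T$.

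We deduce Theorem~\ref{thm:A} from Theorems~\ref{thm:embedding} and~\ref{thm:pbw}. These apply to every connected non-Dynkin quiver without loops, wild ones included, and to every infinite reduced word in its Weyl group.

\subsection{Reflection functors}

The main step concerns a single reflection. For a vertex $i$, let $\fM^i$ and ${}^i\fM$ be the stacks of modules which do not have the simple module $S_i$ as a quotient, respectively as a submodule. The reflection functor identifies them. Their K-groups are quotients of $\bH$ by one-sided ideals, so the Hall product does not descend to them. We lift them to subalgebras.

\begin{thmintro}\label{thm:B}
There are subalgebras $W,W'\subset\bH$, defined by bounds on the degrees of the shuffle variables at $i$, which restrict isomorphically onto the K-groups of $\fM^i$ and ${}^i\fM$. Lusztig's symmetry $T_i$ of $\bU$, suitably normalized, maps $W$ onto $W'$. In each degree it coincides, up to a sign, with the reflection functor.
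\end{thmintro}

\subsection{Hecke operators}

The algebra $\bH_Y$ acts by Hecke correspondences on the K-theory of the quiver varieties whose stability parameter is adjacent to a polarization of $Y$. By \cite{Nak07}, these varieties are moduli spaces of framed torsion-free sheaves on $Y$. Let $C_1,\dots,C_r$ be the exceptional curves and $\mathfrak g$ the corresponding simple Lie algebra.

\begin{thmintro}\label{thm:C}\hfill
\begin{enumerate}
\item The Hecke action of $\bH_Y$ extends along $\iota$ to an action of $\hU$.
\item There is an embedding of algebras $U_q^+(L\mathfrak g)\to\bH_Y$ which sends the Drinfeld generator $x^+_{i,m}$ to a class on the stack of sheaves with $\mathsf{ch}_1=C_i$ and $\chi=m$.
\end{enumerate}
\end{thmintro}

Part (2) is a K-theoretical form of the relations between Hecke operators along $(-2)$-curves proposed in \cite{GKV95}. In the preprojective realization of $U_q^+(L\mathfrak g)$, the index $m$ is the weight of a line bundle on the moduli stack. Here it is an Euler characteristic.

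\subsection{Relation to earlier work}

The closest result is due to Diaconescu, Porta, Sala, Schiffmann and Vasserot \cite{DPSSV26}, and was extended to Kleinian orbifolds in \cite{SSS25}. They identify the nilpotent \emph{cohomological} Hall algebra of $Y$ with a limit of quotients of a standard half of the affine Yangian, with truncated braid operators as transition maps. Two ideas used here come from their paper: approximating coherent sheaves by translates of the module heart, and comparing reflection functors with braid operators. We work in K-theory, and we obtain a subalgebra of the completed double together with a decomposition of that double. The subalgebras of Theorem~\ref{thm:B} let us use the braid operators without truncation.

Braid group actions on quantum toroidal algebras were constructed by Miki \cite{Mik99} and Laurie \cite{Lau23}, following Lusztig \cite{Lus93} and Beck \cite{Bec94}. The degree bounds are modelled on the window categories of \cite{HLS20} and the slope conditions of \cite{Neg20}. Reflection functors on classes coming from Hodge modules are studied in \cite{Lan26}. Algebraic constructions of new currents in other completions appear in \cite{DK00,FJMM16,MZ19}.

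We do not construct a coproduct on the new half, and we do not treat the categorified Hall algebra.

\subsection{Outline}

In \S\ref{s:hall} we recall the Hall algebra of a quiver and factor its double along a torsion pair. Theorem~\ref{thm:B} is proved in \S\ref{s:reflection}, Theorem~\ref{thm:A} in \S\ref{s:mckay}, and Theorem~\ref{thm:C} in \S\ref{s:hecke}. The appendix constructs Lusztig's symmetries in the generality that we need.

\section{Preprojective Hall algebras and their doubles}\label{s:hall}

In this section we fix conventions and prove two factorization results. Throughout, $Q=(I,Q_1)$ is a connected quiver without loops which is not of Dynkin type.

\subsection{The Hall product}\label{ss:hall}

Let $\cA$ be the category of finite-dimensional $\Pi_Q$-modules. Let $\mathcal D$ be the derived category of complexes of $\Pi_Q$-modules with finite-dimensional total cohomology, which is 2-Calabi--Yau. Its objects have classes in $\Z^I=\bigoplus\Z\alpha_i$. We write $\hgt(\gamma)=\sum\gamma_i$, we let $\langle-,-\rangle$ be the Euler form of $Q$, and we let $(-,-)$ be its symmetrization. The derived stack $\fM_\gamma$ of modules of class $\gamma$ is open in the moduli stack of objects of $\mathcal D$; see \cite[\S3.1]{DPS20}.

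A torus $\TT$ acts so that an arrow $h\colon i\to j$ of the doubled quiver $\overline Q$ gives a map $V_i\to qt_hV_j$ between tautological complexes, where $t_{h^*}=t_h^{-1}$. We take the characters $q$ and $t_h$, for $h\in Q_1$, to be independent. Twisting the $V_i$ by characters changes $(t_h)$ by a coboundary, and parameters removed in this way only extend the scalars. So we may also take $t_h=1$ for a tree, and $t_h=t$ for all arrows of an oriented cycle. For affine quivers this gives the torus of the introduction, up to a finite cover. In all cases
\begin{equation}\label{eq:generic}
t_h/t_{h'}\notin q^{\Z}\quad\text{for distinct parallel arrows $h,h'$ of $\overline Q$}\ .
\end{equation}
Let $\F$ be the field generated over $\mathbb Q$ by square roots of the characters of $\TT$.

For an open substack $\mathfrak U$ of finite type consisting of objects of class $\gamma$, put
\[
\sG(\mathfrak U)=\sG_0^{\TT}(\mathfrak U)\otimes_{R(\TT)}\F\cdot\prod_i(\det V_i)^{(\alpha_i,\gamma)/2}\ .
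\]
Square roots of monomials in $q$, $t_h$ and $\det V_i$ are formal. Let $\mathbf q$ and $\mathbf p$ send an extension $M'\to M\to M''$ in a heart to $(M',M'')$ and $M$. For classes $c',c''$ of degrees $\gamma',\gamma''$, set
\[
c'\star c''=\mathbf p_*\big(\mathbf q^*(c'\boxtimes c'')\cdot\det\R\Hom(M'',M')^{1/2}\big)\ ,\qquad
c'c''=(-1)^{\langle\gamma'',\gamma'\rangle}\,c'\star c''\ .
\]
The determinant is computed from
\begin{equation}\label{eq:rhom}
[\R\Hom(M'',M')]=(1+q^2)\sum_i V_i''^\vee V'_i-\sum_{h\colon i\to j}qt_h\,V_i''^\vee V'_j\ .
\end{equation}
If the formal factors are suppressed, this is the usual Hall product twisted by the line bundle $\prod_i(\det V''_i)^{-(\alpha_i,\gamma')}$ and a scalar. We write $\bH=\bigoplus_\gamma\sG(\fM_\gamma)$, with the product $c'c''$.

\subsection{The shuffle algebra}

Put $[x]=x^{1/2}-x^{-1/2}$. Let $\varepsilon(h)=1$ for $h\in Q_1$ and $\varepsilon(h)=-1$ for the other arrows of $\overline Q$, and define
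\[
\zeta_{ij}(x)=\Big(\frac{[q^2x]}{[x]}\Big)^{\delta_{ij}}\prod_{h\colon i\to j}\varepsilon(h)\Big[\frac{x}{qt_h}\Big]\ .
\]
Push a class on $\fM_\gamma$ forward to the smooth stack $\mathfrak R_\gamma$ of representations of $\overline Q$, and multiply it by $(-q)^{\sum_{(i\to j)\in Q_1}\gamma_i\gamma_j}$. The result is a function $R$ of the Chern roots $x_{i,a}$ of the $V_i$. It is the product of $\prod x_{i,a}^{(\alpha_i,\gamma)/2}$ and a Laurent polynomial which is symmetric in the variables of each colour $i$.

\begin{theorem}[Varagnolo--Vasserot, Zhao, Negu\c t]\label{thm:shuffle}
This map identifies $\bH$ with the space of all such functions $R$ which satisfy the wheel conditions
\[
R=0\quad\text{whenever}\quad x_{i,a}=qt_hx_{j,c}\ \text{ and }\ x_{i,b}=q^{-1}t_hx_{j,c}\qquad(h\colon i\to j,\ a\neq b)\ .
\]
The product is
\[
R'R''=\sum R'(X')\,R''(X'')\prod_{x_{i,a}\in X',\ x_{j,b}\in X''}\zeta_{ij}(x_{i,a}/x_{j,b})\ ,
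\]
summed over all splittings $X'\sqcup X''$ of the variables of the appropriate sizes. The algebra $\bH$ is generated by the elements $e_{i,n}=x_{i,1}^n\in\bH_{\alpha_i}$.
\end{theorem}

This is \cite[Theorem~1.2 and \S2]{Neg21}, which uses \cite{VV20,Zha19}. Our twist changes the kernel given there by monomials, and this does not affect the statement.

\begin{remark}\label{rem:products}
The wheel conditions hold because the moment map has no zeros on certain two-dimensional tori of representations \cite[\S2]{Neg21}. Hence a class on a product $\fM_{\gamma_1}\times\dots\times\fM_{\gamma_s}$ gives a function satisfying them in each group of variables, that is, an element of $\bH^{\otimes s}$. The shuffle formula applies to such classes as well. In particular, the Hall product maps $\sG(\fM_\alpha\times\fM_\beta)$ into $\bH_\alpha\bH_\beta$.
\end{remark}

\subsection{The double}\label{ss:double}

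Let $\bU^0=\F[K_i^{\pm1},p_{i,r}]$, with $i\in I$ and $r\in\Z\smallsetminus\{0\}$. Put
\[
g_{i,r}=(q^r+q^{-r})p_{i,r}-\sum_{h\colon i\to j}t_h^r\,p_{j,r}\ ,\qquad
\psi_i^\pm(z)=K_i^{\pm1}\exp\Big(\pm\sum_{r>0}\frac{q^r-q^{-r}}{r}\,g_{i,\pm r}z^{\mp r}\Big)\ .
\]
The algebra $\bU$ is generated by $\bH$, by $\bU^0$, and by $\bH^{\mathsf{op}}$, whose generators are written $f_{i,n}$ and have degree $-\alpha_i$. The relations say that $K_i$ acts by conjugation as $q^{(\alpha_i,\gamma)}$ in degree $\gamma$, and that
\begin{gather*}
[p_{i,r},e_{j,n}]=\delta_{ij}e_{i,n+r}\ ,\qquad [p_{i,r},f_{j,n}]=-\delta_{ij}f_{i,n+r}\ ,\\
[e_i(z),f_j(w)]=\delta_{ij}\,\delta(z/w)\,\frac{\psi_i^+(z)-\psi_i^-(z)}{q-q^{-1}}\ ,
\end{gather*}
where $e_i(z)=\sum e_{i,n}z^{-n}$ and $f_i(z)=\sum f_{i,n}z^{-n}$. Thus $[p_{i,r},R]=(\sum_ax_{i,a}^r)R$ for $R\in\bH$. On products of generators one checks that
\begin{equation}\label{eq:commutator}
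(q-q^{-1})[R,f_i(z)]=\Big(\frac{R(z,\cdot)}{\rho(z)}\Big)_{\!\infty}\psi_i^+(z)-\Big(\frac{R(z,\cdot)}{\rho(z)}\Big)_{\!0}\psi_i^-(z)\ .
\end{equation}
Here one variable of colour $i$ is set equal to $z$, the product $\rho(z)=\prod\zeta_{ji}(x_{j,b}/z)$ runs over the other variables, and the subscripts denote expansions in $z$.

This is the standard Drinfeld double, and $\bU=\bH\otimes\bU^0\otimes\bH^{\mathsf{op}}$; see \cite{NSS21,Neg22}. The matrix expressing the $g_{i,r}$ through the $p_{j,r}$ is invertible. For affine $Q$, therefore, $\bU$ is the quantum toroidal algebra \cite{Neg20,VV20,Neg21}.

Inverting all variables and parameters changes $\zeta_{ij}$ by a sign which is symmetric in $i$ and $j$. So $\bU$ has a semilinear anti-involution $\Omega$ which inverts $q$, $t_h$ and $K_i$, and satisfies $\Omega(e_{i,n})=f_{i,-n}$ and $\Omega(p_{i,r})=p_{i,-r}$.

We filter $\bU$ by the number of $e$'s and $f$'s in a word, which we call its \emph{length}, and then lexicographically by the number of $p$'s. In the associated graded algebra, the three triangular factors commute up to powers of $q$.

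\subsection{Torsion pairs}

Let $\theta\colon\Z^I\to\R$ be linear. The modules whose nonzero quotients all have $\theta>0$, and those whose submodules all have $\theta\le0$, form a torsion pair in $\cA$. Let $\fT,\fF\subset\fM$ be the corresponding open substacks. Choose graded subspaces $\sT,\sF\subset\bH$ which restrict isomorphically onto $\sG(\fT)$ and $\sG(\fF)$. The next result is a variant of the Atiyah--Bott argument; compare \cite{Pad21}.

\begin{proposition}\label{prop:HN}
Multiplication $\sT\otimes\sF\to\bH$ is bijective. For $m>0$, the kernel of restriction to the open substack of modules without a quotient of $\theta\le-m$ is
\[
\sum_{\theta(\beta)\le-m}\bH\,\bH_\beta=\sT\,\sF_{\theta\le-m}\ .
\]
\end{proposition}

\begin{proof}
Let $0\to M'\to M\to M''\to0$ be the torsion sequence of a module of class $\gamma$. Then $M''$ minimizes $\theta$ among the quotients of $M$, and every minimizer is a quotient of $M''$. Choose a total order $\preceq$ on dimension vectors refining the lexicographic order on $(\theta(\beta),-\hgt(\beta))$. Then $[M'']$ is the first class of a quotient of $M$. So the locus $\fZ_{\preceq\beta}\subset\fM_\gamma$ where $[M'']\preceq\beta$ is closed. Let $\bH_{\preceq\beta}$ be the space of classes vanishing on its complement, and put $\alpha=\gamma-\beta$.

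Over the complement of $\fZ_{\prec\beta}$, the map $\mathbf p$ of type $(\alpha,\beta)$ is proper and injective. It is unramified because $\Hom(M',M'')=0$. Hence it is a closed immersion onto the stratum $\fZ_\beta$. The same construction for $\overline Q$ shows that, on classical truncations, it is the base change of a regular immersion into an open substack of $\mathfrak R_\gamma$, with normal bundle $\mathcal N=\Ext^1_{\overline Q}(M',M'')$.

We have $\Ext^2(M'',M')=\Hom(M',M'')^\vee=0$. So $\mathbf q\colon\fZ_\beta\to\fT_\alpha\times\fF_\beta$ is a vector bundle stack, and $\mathbf q^*$ is bijective. Pushforward from $\fZ_\beta$ followed by the Gysin map is multiplication by $\lambda_{-1}(\mathcal N^\vee)$. This is injective, because $\sG(\fT_\alpha\times\fF_\beta)$ is graded by the weight of the scalar automorphisms of $M'$, and $\mathcal N^\vee$ has weight one. Thus the Hall product induces
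\[
\sG(\fT_\alpha\times\fF_\beta)\xrightarrow{\ \sim\ }\bH_{\preceq\beta}/\bH_{\prec\beta}\ .
\]
By Remark~\ref{rem:products} we get $\bH_{\preceq\beta}=\sum_{\beta'\preceq\beta}\bH_{\gamma-\beta'}\bH_{\beta'}$. It follows that the exterior product $\sG(\fT_\alpha)\otimes\sG(\fF_\beta)\to\sG(\fT_\alpha\times\fF_\beta)$ is surjective.

To see that it is injective, let $c\in\bH_\alpha\otimes\bH_\beta$ vanish on $\fT_\alpha\times\fF_\beta$. Stratify the complement as above, one factor at a time. This writes the class of $c$ as a sum of partial Hall products of classes on triple products. By Remark~\ref{rem:products}, $c$ lies in $J\otimes\bH_\beta+\bH_\alpha\otimes J'$, where $J$ and $J'$ are the kernels of restriction to $\fT_\alpha$ and $\fF_\beta$.

Hence $\sT_\alpha\otimes\sF_\beta\simeq\bH_{\preceq\beta}/\bH_{\prec\beta}$, which gives both assertions.
\end{proof}

\begin{proposition}\label{prop:double}
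Assume that $\theta<0$ on all nonzero modules in $\fF$, and put $\sP=\sT\,\Omega(\sF)$. Multiplication gives an isomorphism
\[
\sT\otimes\Omega(\sF)\otimes\bU^0\otimes\sF\otimes\Omega(\sT)\simeq\bU\ .
\]
For $m>0$ we have $\sum_{\theta(\beta)\le-m}\bU\,\bU_\beta=\sP\,\bU^0\,\Omega(\sP)_{\theta\le-m}$. In particular, this left ideal meets $\bH$ in $\sT\,\sF_{\theta\le-m}$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:HN}, the first assertion holds in the associated graded algebra of \S\ref{ss:double}. So it holds in $\bU$, compatibly with length. Note that $\sP$ consists of scalars and of elements with $\theta>0$.

It remains to prove that $uy\in\sP\,\bU^0\,\Omega(\sP)_{\theta\le s}$ whenever $y$ has $\theta$-degree $s$. Fix a bound on the sum of the lengths of $u$ and $y$. Then $s$ takes finitely many values, and we use ascending induction on $s$. Expand $y$ in $\sP\,\bU^0\,\Omega(\sP)$. The last factors have degree at most $s$, so we may assume $y\in\Omega(\sP)$. Now expand $u$. A term whose last factor is a scalar has the required form. For any other last factor $y'$, the product $y'y$ has degree less than $s$, and induction applies.
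\end{proof}

Set $\bN_m=\sum_{\hgt(\beta)\le-m}\bU\,\bU_\beta$. Taking $\theta=\hgt$ above gives
\[
\hU_\gamma:=\varprojlim_m\,(\bU/\bN_m)_\gamma=\prod_{\beta\in\N^I}\bH_{\gamma+\beta}\otimes\bU^0\otimes\Omega(\bH_\beta)\ .
\]
The product and $\Omega$ extend continuously to $\hU=\bigoplus_\gamma\hU_\gamma$. The \emph{leading term} of an element of $\hU$ is its image in $\bU/\bN_1=\bH\otimes\bU^0$.

\section{Reflection functors and Lusztig's symmetries}\label{s:reflection}

In this section we prove Theorem~\ref{thm:B}. We fix a vertex $i$ and put $E=e_{i,0}$, $F=f_{i,0}$ and $K=K_i$. We abbreviate $\sum_n\bH e_{i,n}$ to $\bH e_i$, and similarly for other one-sided ideals. Reversing an arrow changes the shuffle realization by a sign in each degree, so we may assume that $i$ is a source of $Q$.

\subsection{Windows}

In degree $\gamma$, write $x_1,\dots,x_n$ for the variables of colour $i$. Write $u_1,\dots,u_N$ for the Chern roots $t_hx_{j,b}$ of $\widetilde V=\bigoplus_{h\colon i\to j}t_hV_j$. We call $m=(\alpha_i,\gamma)=2n-N$ the \emph{weight}. When one multiplies by $e_{i,r}$ on the left or on the right, the new variable $x$ contributes the factor $x^r\lambda(x)$ or $x^r\rho(x)$, where
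\[
\lambda(x)=\prod_c[q^{-1}x/u_c]\prod_b\frac{[q^2x/x_b]}{[x/x_b]}\ ,\qquad
\rho(x)=\prod_c[qx/u_c]\prod_b\frac{[q^{-2}x/x_b]}{[x/x_b]}\ .
\]
Both have order $x^{N/2}$ at $\infty$ and $x^{-N/2}$ at $0$. The ratio $\lambda/\rho$ tends to $q^m$ at $\infty$ and to $q^{-m}$ at $0$.

Let $W\subset\bH$ consist of the functions in which all exponents of the $x_a$ lie in $(-N/2,N/2]$. Define $W'$ in the same way with $[-N/2,N/2)$. The orders just given show that both are subalgebras. For $J\subset\{1,\dots,N\}$ of size $n$, put
\[
\ev_J(R)=\frac{R(q^{-1}u_J)}{\prod_{a,b\in J}[q^2u_a/u_b]}\ ,\qquad
\ev'_J(R)=\frac{R(qu_J)}{\prod_{a,b\in J}[q^2u_a/u_b]}\ .
\]
Then $\ev_J$ vanishes on $\bH e_i$ and $\ev'_J$ vanishes on $e_i\bH$. Let $\mathbb K$ be the field of rational functions in the square roots of the variables of the other colours.

\begin{lemma}\label{lem:interpolation}
Let $R$ be a symmetric Laurent polynomial in $x_1,\dots,x_n$ over $\mathbb K$, whose exponents lie in a range of $N$ consecutive values. Assume that $R$ vanishes for $(x_1,x_2)=(qu_a,q^{-1}u_a)$, for every $a$. If $R(qu_J)=0$ for all $J$ of size $n$, then $R=0$. The same holds with $q^{-1}u_J$. In particular $R=0$ if $n>N$.
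\end{lemma}

\begin{proof}
We use induction on $N$. The cases $n=0$ and $N=0$ are clear. The polynomial $R(qu_N,x_2,\dots,x_n)$ is divisible by $\prod_{b\ge2}(x_b-q^{-1}u_N)$. By \eqref{eq:generic}, the quotient satisfies the hypotheses for $u_1,\dots,u_{N-1}$, so it is zero. Hence $R$ is divisible by $\prod_b(x_b-qu_N)$. The new quotient again satisfies the hypotheses for $u_1,\dots,u_{N-1}$, so it is zero too.
\end{proof}

\begin{lemma}\label{lem:window}
We have $\bH=W\oplus\bH e_i=W'\oplus e_i\bH$. The common kernel of the $\ev_J$ is $\bH e_i$, and that of the $\ev'_J$ is $e_i\bH$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:interpolation}, it suffices to show that $\bH=W+\bH e_i=W'+e_i\bH$. The two cases are alike, and we treat the first.

Suppose that the largest exponent $d$ of $x_1$ in $R$ lies above the window. Let $r$ be maximal such that $(x_1\cdots x_r)^d$ has a nonzero coefficient in $R$. This coefficient, multiplied by $\prod_cu_c^{r/2}$, satisfies the wheel conditions. So it is an element $R_1\in\bH$, and all its exponents are less than $d$.

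Consider $R_1\,e_{i,d-N/2}^{\,r}$. Recall that $e_{i,l}^{\,r}=[r]_q!\,(x_1\cdots x_r)^l$, and send $x_1,x_2,\dots$ to infinity in turn. This shows that the product has the same invariants $(d,r)$ as $R$, with a proportional coefficient. Subtracting a multiple of it lowers $(d,r)$ lexicographically. Its exponents are bounded below by the minimum of $d-N$ and the exponents of $R$, and $d-N$ is not below the window.

We can therefore remove all exponents above the window. The symmetric procedure at $0$ then removes those below it, without creating new ones above.
\end{proof}

\subsection{The reflection functor}

A module gives a complex $q^{-1}V_i\to\widetilde V\to qV_i$. It lies in $\fM^i$ when the second map is surjective, and in ${}^i\fM$ when the first is injective. The derived reflection functor $\Sigma_i$ is a $\TT$-equivariant dg autoequivalence of $\mathcal D$ \cite{BIRS09,SY13,BKT14}. It sends $S_i$ to $S_i[-1]$. It induces an isomorphism $\fM^i_\gamma\simeq{}^i\fM_{s_i\gamma}$, which replaces $V_i$ by $q\ker(\widetilde V\to qV_i)$ and preserves the composite $\widetilde V\to q^2\widetilde V$.

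On tautological classes, $\Sigma_i$ replaces $V_i$ by $q\widetilde V-q^2V_i$. This substitution preserves \eqref{eq:rhom}, and we use it to transport formal square roots. Thus $\Sigma_i$ identifies the products $\star$ of any two hearts which it relates.

\begin{lemma}\label{lem:geometric}
Restriction gives $W\simeq\sG(\fM^i)$ and $W'\simeq\sG({}^i\fM)$. If $R\in W_\gamma$ and $R'\in W'_{s_i\gamma}$ correspond under $\Sigma_i$, then
\[
\ev'_{J^c}(R')=\pm\,\ev_J(R)
\]
for all $J$, with a sign which depends only on $\gamma$.
\end{lemma}

\begin{proof}
Let $\mathfrak N$ be the stack of representations of $\overline Q$ which satisfy the preprojective relation at $i$ and have $\widetilde V\to qV_i$ surjective. It is cut out transversally, in an open substack of $\mathfrak R_\gamma$, by a section of $q^2\mathsf{End}(V_i)$. It contains $\fM^i$ as a closed substack.

Let $z_J\in\mathfrak N$ be the point where $\widetilde V\to qV_i$ is the projection onto the coordinates in $J$ and all other maps vanish. It is fixed by $\TT$ and by the maximal tori at the other vertices, and $V_i$ has weights $q^{-1}u_J$ there. Let $c$ be the direct image in $\mathfrak N$ of $R|_{\fM^i}$. The self-intersection formula contributes $\prod_{a,b\in J}(1-q^{-2}u_b/u_a)$, so
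\[
\ev_J(R)=\pm\,q^{\sum_{j\ne i}\gamma_j^2-(\gamma,\gamma)/2}\;c|_{z_J}\ .
\]
Hence $\ev_J$ factors through $\sG(\fM^i)$. Restriction to $\fM^i$ is surjective and kills $\bH e_i$, so Lemma~\ref{lem:window} gives $W\simeq\sG(\fM^i)$.

The same argument applies to $\ev'$, with the stack $\mathfrak N'$ defined by injectivity of the first map. The reflection extends to an isomorphism $\mathfrak N\simeq\mathfrak N'$, which takes $z_J$ to the coordinate point indexed by $J^c$. The power of $q$ above is invariant under $s_i$.
\end{proof}

\subsection{The symmetry}

For $x\in\bU$ of weight $m$, put
\[
Dx=Ex-q^{-m}xE\ ,\qquad D'x=Ex-q^{m}xE\ .
\]
Call a homogeneous element $x$ \emph{extremal} if it has weight $-a\le0$, commutes with $F$, and satisfies $D^{a+1}x=0$. In this weight $D^{a+1}=D'^{\,a+1}$, and the last condition is the quantum Serre relation. Let $\mathbf L\subset\bU$ be generated by $e_{i,n}$, $f_{i,n}$ and $K^{\pm1}$. The following is proved in Appendix~\ref{s:appendix}.

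\begin{proposition}\label{prop:lusztig}
There is an automorphism $T$ of $\bU$ with the following properties.
\begin{enumerate}
\item It maps $\bU_\gamma$ to $\bU_{s_i\gamma}$, preserves $\mathbf L$, commutes with $\Omega$, and fixes $p_{j,r}$ for $j\ne i$.
\item $T(E)=-FK$, and $T(x)=D'^{\,a}x/[a]_q!$ for $x$ extremal of weight $-a$.
\item $T(g_{i,r})+q^{-2r}g_{i,r}\in e_i\mathbf Lf_i$.
\end{enumerate}
\end{proposition}

We normalize it by $T_i(x)=T(K^{-1}xK)$. This also commutes with $\Omega$.

\begin{theorem}\label{thm:reflection}
We have $T_i(W)=W'$. Under the identifications of Lemma~\ref{lem:geometric}, $T_i$ equals $\pm\Sigma_i$ on $W_\gamma$, with a sign which depends only on $\gamma$.
\end{theorem}

\begin{proof}
We fix the components of $\gamma$ away from $i$, so that $N$ is fixed and $n$ varies.

\emph{Step 1: $T(W)\subset W'$.} The limits of $\lambda/\rho$ show that $D$ preserves $W$ and $D'$ preserves $W'$. For $R\in W$ and $R'\in W'$, put
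\[
\partial R=\lim_{x\to\infty}\frac{R(x,\cdot)}{\rho(x)}\in W\ ,\qquad
\partial'R'=\lim_{x\to0}\frac{R'(x,\cdot)}{\rho(x)}\in W'\ .
\]
The constant term of \eqref{eq:commutator} reads
\begin{equation}\label{eq:F}
(q-q^{-1})[R,F]=(\partial R)K\ ,\qquad(q-q^{-1})[R',F]=-(\partial'R')K^{-1}\ .
\end{equation}
It follows that $\partial D-D\partial=q^m-q^{-m}$ in weight $m$. So $D$ and $\partial$ make $W$ a $U_q(\mathfrak{sl}_2)$-module. Its weights lie in $[-N,N]$ by Lemma~\ref{lem:interpolation}, so it is a sum of finite-dimensional simple modules.

A lowest weight vector $R$ satisfies $\partial R=0$. It is therefore extremal and lies in $W'$, which gives $T(R)\in W'$. Moreover, if $R\in W$ has weight $m$ and $T(R)\in W'$, then
\begin{equation}\label{eq:TD}
T(DR)=q^{-m}\,[T(R),F]\,K=-\frac{q^{-m}}{q-q^{-1}}\,\partial'T(R)\ \in\ W'\ .
\end{equation}
This proves the claim.

\emph{Step 2: tautological classes.} By Lemma~\ref{lem:window}, $T$ induces a map $\tau\colon\bH/\bH e_i\to\bH/e_i\bH$. The element $T(e_{i,r})\in\mathbf L$ has degree $-\alpha_i$, so it lies in $\mathbf Lf_i$. Hence, for every $R\in\bH$,
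\[
T(R)\equiv\tau(R)\pmod{e_i\bU+\bU f_i}\ .
\]
This characterizes $\tau$, because $\bH\cap(e_i\bU+\bU f_i)=e_i\bH$. By Proposition~\ref{prop:lusztig},
\[
T(p_{i,r})\ \in\ q^{-r}\sum_{h\colon i\to j}t_h^r\,p_{j,r}-q^{-2r}p_{i,r}+e_i\mathbf Lf_i\ .
\]
Commutators with $e_i\mathbf Lf_i$ lie in $e_i\bU+\bU f_i$. Applying $T$ to $[p_{j,r},R]$, we draw two conclusions. First, $\tau$ is linear over the ring $\mathbb A$ of symmetric Laurent polynomials in the variables of the other colours. Second, $\tau$ carries multiplication by $\sum_ax_a^r$ to multiplication by $q^{-r}\sum_cu_c^r-q^{-2r}\sum_ax_a^r$. The value of the former at $q^{-1}u_J$ equals the value of the latter at $qu_{J^c}$.

Since $\mathbb K$ is flat over $\mathbb A$, Lemma~\ref{lem:interpolation} shows that the $\ev_J$ embed $W_\gamma\otimes_{\mathbb A}\mathbb K$ in $\bigoplus_J\mathbb K$. The power sums act on the summands by pairwise distinct characters. So the image is a coordinate subspace, and there are $c_J\in\mathbb K$ such that
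\begin{equation}\label{eq:cJ}
\ev'_{J^c}(T(R))=c_J\,\ev_J(R)\qquad\text{for all }R\in W_\gamma\ .
\end{equation}

\emph{Step 3: the constants.} If $n=0$, then $R$ is extremal of weight $-N$, and $T(R)\equiv(-q)^{-N}RE^N/[N]_q!$ modulo $e_i\bH$. Evaluating at $x_a=qu_a$ gives $c_\emptyset=(-q)^{-N}$.

Now let $R\in W$ have weight $m=2n-N$ with $n<N$, and let $|J|=n+1$. For $a\in J$ put
\[
\kappa_{J,a}=\frac{\prod_{c\notin J}[q^2u_c/u_a]}{\prod_{b\in J\smallsetminus a}[u_a/u_b]}\ne0\ .
\]
The shuffle formula gives
\begin{equation}\label{eq:evD}
\ev_J(DR)=\ev_J(ER)=(-1)^N\sum_{a\in J}\kappa_{J,a}\,\ev_{J\smallsetminus a}(R)\ .
\end{equation}
By induction on $n$, the coordinate subspace in Step 2 is therefore all of $\bigoplus_J\mathbb K$.

Let $R'=T(R)\in W'$, and consider the rational function
\[
\varphi(x)=\frac{R'(x,qu_{J^c})}{\prod_{c\notin J}[qx/u_c]\ \prod_{a\in J}[q^{-1}x/u_a]}\ .
\]
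It vanishes at $\infty$ and is regular at $0$. By the wheel conditions, its only possible poles are the points $qu_a$ with $a\in J$. Comparing its denominator with $\rho$ at $0$ gives $(\partial'R')(qu_{J^c})=q^{m+2}\varphi(0)$. The residue theorem for $\varphi\,dx/x$ now yields
\begin{equation}\label{eq:evpartial}
\ev'_{J^c}(\partial'R')=-(q-q^{-1})\,q^{m+2}\sum_{a\in J}\kappa_{J,a}\,\ev'_{J^c\cup a}(R')\ .
\end{equation}
Combining \eqref{eq:TD}--\eqref{eq:evpartial}, we find $c_J=(-1)^Nq^2c_{J\smallsetminus a}$ for every $a\in J$. Hence
\[
c_J=(-1)^{N(|J|+1)}\,q^{2|J|-N}\ .
\]
The normalization of $T_i$ removes the power of $q$. Lemmas~\ref{lem:window} and~\ref{lem:geometric} then show that $T_i=\pm\Sigma_i$ on $W_\gamma$. In particular $T_i(W)=W'$.
\end{proof}

\section{McKay correspondence for K-theoretical Hall algebras}\label{s:mckay}

In this section we pass to the limit of infinitely many reflections. We then specialize to the Kleinian resolution.

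\subsection{Limit hearts}

Let $i_1,i_2,\dots$ be an infinite reduced word. Thus the roots $\beta_k=s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}$ are positive and pairwise distinct. Put
\[
\Phi_k=\Sigma_{i_1}\cdots\Sigma_{i_k}\ ,\qquad\cA_k=\Phi_k(\cA)\ ,\qquad B_k=\Phi_{k-1}(S_{i_k})\ ,
\]
and let $\fM_k$ be the stack of objects of $\cA_k$. The following description is standard; see \cite[\S5]{BKT14}.

\begin{lemma}\label{lem:tilt}
The $B_k$ are modules. The iterated extensions of $B_1,\dots,B_k$ form the torsion class of a torsion pair $(\cX_k,\cY_k)$ in $\cA$. The heart $\cA_k$ consists of the complexes in degrees $0,1$ with $\cH^0\in\cY_k$ and $\cH^1\in\cX_k$.
\end{lemma}

\begin{proof}
We use induction on $k$. The object $B_k$ is simple in $\cA_{k-1}$ and has positive class, so it lies in $\cY_{k-1}$. The heart $\cA_k$ is generated by $B_k[-1]$ and by the objects of $\cA_{k-1}$ which receive no map from $B_k$. Hence it lies in degrees $0,1$. It is therefore the tilt at the torsion class $\cA\cap\cA_k[1]$, which contains $\cX_{k-1}$ and $B_k$. The intersection of this class with $\cY_{k-1}$ lies in $\cA_{k-1}\cap\cA_k[1]$, so it consists of sums of copies of $B_k$.
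\end{proof}

Let $\cX=\bigcup\cX_k$ and $\cY=\bigcap\cY_k$. They form a torsion pair. The \emph{limit heart} $\cB$ consists of the complexes in degrees $0,1$ with $\cH^0\in\cY$ and $\cH^1\in\cX$.

Since $\hgt(\beta_k)\to\infty$, the pairs $(\cX_k,\cY_k)$ and $(\cX,\cY)$ agree on modules of any bounded dimension once $k$ is large. Let $\fB_\gamma^{<m}$ be the stack of objects of $\cB$ of class $\gamma$ with $\dim\cH^1<m$. For $k\gg0$ it coincides with the open substack of $\fM_{k,\gamma}$ defined by the same inequality. We set
\[
\bH_\cB=\bigoplus_\gamma\ \varprojlim_m\ \sG(\fB_\gamma^{<m})\ .
\]
For an extension $M'\to M\to M''$ in $\cB$ or in $\cA_k$, the long exact sequence gives
\begin{equation}\label{eq:bounds}
\dim\cH^1(M'')\le\dim\cH^1(M)\ ,\qquad\dim\cH^1(M')\le\dim\cH^1(M)+\hgt[M'']\ .
\end{equation}
So, for fixed classes and $k\gg0$, the Hall correspondences of $\cB$ and $\cA_k$ coincide over $\fB^{<m}$. In particular, the formulas of \S\ref{ss:hall} define an associative product on $\bH_\cB$.

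\subsection{The embedding}\label{ss:embedding}

Put $T_{(k)}=T_{i_1}\cdots T_{i_k}$ and $\bH_k=T_{(k)}(\bH)\subset\bU$. Let
\[
\cl_k\colon\bH_{k,\gamma}\xrightarrow{\ \sim\ }\sG(\fM_{k,\gamma})
\]
be $\pm\Phi_k\circ T_{(k)}^{-1}$. By Lemma~\ref{lem:window} and Theorem~\ref{thm:reflection}, we can choose the signs, inductively in $k$ and for each $\gamma$, so that the following holds.

\begin{itemize}
\item[$(\ast)$] For every $x\in\bH_k$ there is $x^\circ\in\bH_k\cap\bH_{k-1}$ with $x-x^\circ\in\bH_k\,\bH_{k,-\beta_k}$, such that $\cl_k(x)$ and $\cl_{k-1}(x^\circ)$ agree on $\fM_k\cap\fM_{k-1}$.
\end{itemize}
Indeed, one takes for $x^\circ$ the component of $x$ in $T_{(k)}(W)=T_{(k-1)}(W')$.

We make one more adjustment of signs. In degrees $\gamma',\gamma''$ we have $\cl_k(xy)=\epsilon_k(\gamma',\gamma'')\,\cl_k(x)\star\cl_k(y)$, where $\epsilon_k$ is a $\{\pm1\}$-valued cocycle on $\Z^I$ with commutator $(-1)^{(\gamma',\gamma'')}$. By a diagonal argument, the $\epsilon_k$ converge pointwise along a subsequence. The limit differs from $(-1)^{\langle\gamma'',\gamma'\rangle}$ by a symmetric cocycle. This is a coboundary, because $\Z^I$ is free. Multiply all the $\cl_k$ by the same corresponding function of $\gamma$. Then $(\ast)$ still holds. In addition, for any fixed pair of degrees, $\cl_k$ respects the product $c'c''$ for infinitely many $k$.

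\begin{theorem}\label{thm:embedding}
There is a closed embedding of algebras $\iota\colon\bH_\cB\to\hU$, characterized as follows. Fix $\gamma$ and $m>0$, and let $k\gg0$. If $c\in\bH_{\cB,\gamma}$ and $x\in\bH_{k,\gamma}$ satisfy $\cl_k(x)=c$ on $\fB_\gamma^{<m}$, then
\[
\iota(c)\equiv x\pmod{\bN_m}\ .
\]
The leading term of $\iota(c)$ lies in $\bH$, and it agrees with $\pm c$ on the stack of modules in $\cY$.
\end{theorem}

\begin{proof}
The torsion pair $(\cY_k,\cX_k[-1])$ of $\cA_k$ is the one defined by the linear form $\hgt$. So $\dim\cH^1(M)<m$ holds exactly when $M$ has no quotient in $\cA_k$ of height at most $-m$. Apply Propositions~\ref{prop:HN} and~\ref{prop:double} to $\theta=\hgt\circ s_{i_1}\cdots s_{i_k}$, and transport them by $T_{(k)}$. For $k\gg0$ they give
\[
\sG(\fB_\gamma^{<m})\simeq\bH_{k,\gamma}/(\bH_{k,\gamma}\cap\bN_m)\ \hookrightarrow\ (\bU/\bN_m)_\gamma\ .
\]
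As soon as $\hgt(\beta_k)\ge m$, property $(\ast)$ shows that the injections for $k$ and $k-1$ agree. Hence this injection does not depend on $k\gg0$, and it is compatible with changing $m$. Its inverse limit is a closed embedding $\iota$.

Let $c',c''$ have degrees $\gamma',\gamma''$. Fix $m$, and let $m'=m+|\hgt(\gamma'')|$. Choose a large $k$ for which $\cl_k$ respects the product in these degrees. Choose $x',x''\in\bH_k$ representing $c',c''$ on $\fB^{<m'}$. By \eqref{eq:bounds}, $x'x''$ represents $c'c''$ on $\fB^{<m}$. Since $\bN_{m'}\bU_{\gamma''}\subset\bN_m$, we get
\[
\iota(c'c'')\equiv x'x''\equiv\iota(c')\iota(c'')\pmod{\bN_m}\ .
\]
So $\iota$ is multiplicative.

Finally, take $m=1$ and apply $(\ast)$ repeatedly to pass from $\bH_k$ down to $\bH_0=\bH$. Each step changes $x$ by an element of $\bN_1$. It preserves the restriction to the modules in $\cY$, because these lie in every $\cA_l$.
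\end{proof}

\subsection{The triangular decomposition}

The objects of $\cY$ and of $\cX[-1]$ form open substacks, of finite type in each class. Choose graded subspaces $\sT,\sF\subset\bH_\cB$ which restrict isomorphically onto their K-groups. We identify $\bH_\cB$ with its image under $\iota$. The symbol $\hot$ means that, in each total degree, we take the direct product over the degrees of the factors.

\begin{theorem}\label{thm:pbw}
Multiplication gives isomorphisms
\[
\sT\hot\sF\simeq\bH_\cB\qquad\text{and}\qquad\sT\hot\Omega(\sF)\hot\bU^0\hot\sF\hot\Omega(\sT)\simeq\hU\ .
\]
\end{theorem}

\begin{proof}
The degrees of $\sT$ lie in $\N^I$ and those of $\sF$ in $-\N^I$. Given finitely many degrees and a large $m$, take $k\gg0$. By Theorem~\ref{thm:embedding}, in these degrees we can replace $\sT$ and $\sF$ by subspaces of $\bH_k$ congruent to them modulo $\bN_m$. These restrict isomorphically onto the K-groups of the stacks of $\cY_k$ and $\cX_k[-1]$. So Propositions~\ref{prop:HN} and~\ref{prop:double} apply to them after transport by $T_{(k)}$, which commutes with $\Omega$.

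In a fixed total degree, only finitely many degrees of $\sF$ have height above a given bound. So Proposition~\ref{prop:HN} gives the first isomorphism modulo each $\bN_m$, and hence in the limit.

Similarly, only finitely many degrees contribute to $(\sT\otimes\Omega(\sF))_\nu$. By Proposition~\ref{prop:double}, multiplication
\[
(\sT\otimes\Omega(\sF))_\nu\otimes T_{(k)}(\bU^0)\longrightarrow(\bU/\bN_1)_\nu
\]
is bijective for $k\gg0$. The case $\nu=0$ shows that $T_{(k)}(\bU^0)$ maps isomorphically onto $(\bU/\bN_1)_0=\bU^0$. As $\bN_1$ is a left ideal, we may replace $T_{(k)}(\bU^0)$ by $\bU^0$.

Let $\{b\}$ be the products of homogeneous basis vectors of $\sT$ and $\Omega(\sF)$, and let $\overline b$ be their leading terms. We have shown that $\{\overline b\}$ is a basis of $\bH\bU^0$ as a right $\bU^0$-module. Hence $\{\Omega(\overline b)\}$ is a basis of $\bU^0\Omega(\bH)$ as a left $\bU^0$-module. If $b'$ has height $m$ and $u\in\bU^0$, then
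\[
b\,u\,\Omega(b')\equiv\overline b\,u\,\Omega(\overline{b'})\pmod{\bN_{m+1}}\ .
\]
So the second multiplication map is bijective on each graded piece $\bN_m/\bN_{m+1}=\bH\otimes\bU^0\otimes\Omega(\bH_{\hgt=m})$. Both sides are complete, so it is bijective.
\end{proof}

\subsection{The Kleinian resolution}\label{ss:kleinian}

Let $Q$ be the McKay quiver, with minimal imaginary root $\delta$. The dg McKay equivalence identifies $\mathcal D$ with the properly supported derived category of $Y$, compatibly with moduli stacks and Hall correspondences. It identifies $\cA$ with the tilt of the category of sheaves at $(\mathscr T,\mathscr F)$. The sheaves in $\mathscr F$ are pure of dimension one, $S_i=\mathscr O_{C_i}(-1)[1]$ for $1\le i\le r$, and points have class $\delta$. See \cite[\S\S2.2, 3.1]{DPS20}.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Choose an ample divisor $L$ in the lattice spanned by the $C_i$, and put $d(\gamma)=L\cdot\mathsf{ch}_1(\gamma)$. Then
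\[
w(\gamma)=\gamma-d(\gamma)\delta
\]
is a translation in the affine Weyl group. Lengths of powers of a translation add. So repeating a reduced expression of $w$, of length $\ell$, gives an infinite reduced word.

The linear form $\hgt\circ w^{-k}=\hgt+k\,\hgt(\delta)\,d$ is positive on the nonzero objects of $\cA_{k\ell}$. Hence $\cX_{k\ell}$ consists of the modules on whose nonzero quotients this form is negative. Letting $k\to\infty$, we see that $\cX$ consists of the modules whose nonzero quotients all have $d<0$.

Now $(\mathscr F[1],\mathscr T)$ is a torsion pair in $\cA$. We have $d<0$ on the nonzero objects of $\mathscr F[1]$, and $d\ge0$ on $\mathscr T$. Therefore $(\cX,\cY)=(\mathscr F[1],\mathscr T)$, and $\cB$ is the category of properly supported sheaves on $Y$. The stacks $\fB_\gamma^{<m}$ are cofinal among the open substacks of finite type, so $\bH_\cB=\bH_Y$. Theorems~\ref{thm:embedding} and~\ref{thm:pbw} now give the result.
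\end{proof}

\section{Hecke operators}\label{s:hecke}

In this section we prove Theorem~\ref{thm:C}.

\subsection{Framed objects}

We return to an arbitrary limit heart. Let $Q'$ be obtained from $Q$ by adding a framing vertex $\infty$ and some arrows from it to $Q$, with new independent parameters. We extend scalars accordingly, and use primes for objects attached to $Q'$. We keep the same reduced word. We choose the signs of \S\ref{ss:embedding} for $Q'$ and restrict them to $Q$.

Let $\fL$ be the stack of $\Pi_{Q'}$-modules $M$ with $\dim M_\infty=1$ and
\[
\Hom(\cX,M)=0=\Hom(M,\cY)\ .
\]
Define $\fL_k$ in the same way with $(\cX_k,\cY_k)$. In each class, $\fL_k=\fL$ for $k\gg0$. Up to a trivial $\mathbb G_m$-gerbe, $\fL_0$ is the usual union of Nakajima varieties, and $\fL_k$ is the one for the Weyl chamber of $s_{i_1}\cdots s_{i_k}$. The algebra $\bH_\cB$ acts on $\sG(\fL)$ through the Hecke correspondence of triangles $M'\to M\to M''$, with $M'\in\cB$ and $M,M''\in\fL$.

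\begin{theorem}\label{thm:hecke}
There is a graded isomorphism $\sG(\fL)\simeq\sG(\fL_0)$ under which the Hecke action of $\bH_\cB$ is the pullback along $\iota$ of an action of $\hU$. The latter extends the Hecke action of $\bH$ on $\sG(\fL_0)$.
\end{theorem}

\begin{proof}
Sending $e_{i,n},f_{i,n},K_i,g_{i,r}$ to the elements with the same names gives a homomorphism $\bU\to\bU'$. It commutes with the $T_i$, by Proposition~\ref{prop:lusztig}. Let $\mathbf P=\bH'\,\bU'^{\,0}\,\Omega(\bH)$. This subalgebra is generated by the image of $\bU$ and by $e_{\infty,n}$, $p_{\infty,r}$ and $K_\infty^{\pm1}$. So it is stable under $T_i^{\pm1}$ for $i\in I$.

Write $\mathbf P_{[0]}$ and $\mathbf P_{[1]}$ for its parts of degree $0$ and $1$ at $\infty$. The character of $\mathbf P_{[0]}$ which kills all $e,f,p$ and sends each $K_j$ to $1$ is invariant under the $T_i$. Consider the $\bU$-module
\[
\mathbb V=\mathbf P_{[1]}\otimes_{\mathbf P_{[0]}}\F=\bH'_{[1]}\Big/\sum_{i\in I}\bH'_{[1]}e_i\ .
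\]
Its degrees are bounded below, so $\hU$ acts on it. Proposition~\ref{prop:HN}, with $\theta(\alpha_i)=-1$ for $i\in I$ and $\theta(\alpha_\infty)\gg0$, gives $\mathbb V=\sG(\fL_0)$.

Transport this description by $T_{(k)}$. Then $\cl_k$ identifies $\mathbb V$ with the K-group of the stack of objects $M\in\cA'_k$, of degree one at $\infty$, such that $\Hom(M,\cA_k)=0$. By Lemma~\ref{lem:tilt} this stack is $\fL_k$. The elements $x$ and $x^\circ$ in $(\ast)$ have the same image in $\mathbb V$. So, in each degree, the resulting isomorphism $\mathbb V\simeq\sG(\fL)$ does not depend on $k\gg0$.

In a Hecke triangle, $\cH^1(M')$ is a quotient of $M''$. Hence, for fixed classes and $k\gg0$, the Hecke correspondences of $\cB$ and $\cA_k$ agree. Thus $c\in\bH_\cB$ acts as any representative $x\in\bH_k$ of it on $\fB^{<m}$, for $m$ large. Since $\bN_m$ kills the given graded piece of $\mathbb V$, this is the action of $\iota(c)$.
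\end{proof}

\subsection{Drinfeld relations}

We use the notation of \S\ref{ss:kleinian}. Part (1) of Theorem~\ref{thm:C} is Theorem~\ref{thm:hecke} for this reduced word.

\begin{proof}[Proof of Theorem~\ref{thm:C}(2)]
We first note that if a homogeneous $x\in\bU$ lies in $\bH_k$ for infinitely many $k$, then $x\in\iota(\bH_Y)$. Indeed, by Theorem~\ref{thm:embedding} it is congruent modulo every $\bN_m$ to an element of this closed subspace.

The elements $e_{i,0},f_{i,0},K_i$ define a homomorphism $U_q(\widehat{\mathfrak g})\to\bU$. The Serre relations hold because $e_{j,0}$ is extremal for each vertex $i\ne j$. This homomorphism is injective on the positive part: an element of minimal degree in the kernel would be killed by all of Lusztig's skew derivations, hence zero \cite[1.2.15 and 33.1.3]{Lus93}. It is then injective by the triangular decomposition. Our $T_i$ restrict to the braid operators of \cite{Bec94}, up to scalars on each graded piece.

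Recall from \cite{Bec94} the commuting operators $T_{\omega_i}$ and the elements
\[
b_{i,m}=T_{\omega_i}^{m}T_i^{-1}(e_{i,0})\qquad(1\le i\le r,\ m\in\Z)
\]
of degree $m\delta-\alpha_i$. They lie in the Drinfeld--Jimbo positive part for $m>0$, and are fixed by $T_{\omega_j}$ for $j\ne i$. Up to scalars, they are the Drinfeld generators $x^-_{i,m}$ multiplied by $K_{m\delta-\alpha_i}$. The Cartan factors change products by a symmetric bicharacter, so they do not affect the relations.

Let $\sigma$ be the anti-involution which fixes the $e_{i,0}$ and $f_{i,0}$ and inverts the $K_i$. Then the elements $\sigma(b_{i,m})$, suitably rescaled, are the Drinfeld generators of a copy of $U_q^+(L\mathfrak g)$. Up to scalars, $\sigma T_i\sigma=T_i^{-1}$. Also $w^{-1}(\alpha_i)=\alpha_i-(L\cdot C_i)\delta$. Hence, again up to scalars,
\[
T_{(\ell)}^{-1}=\sigma\Big(\prod_jT_{\omega_j}^{L\cdot C_j}\Big)\sigma\qquad\text{and}\qquad T_{(k\ell)}^{-1}\,\sigma(b_{i,m})=\sigma(b_{i,\,m+k\,L\cdot C_i})\ .
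\]
The right-hand side lies in $\bH$ for $k\gg0$. So $\sigma(b_{i,m})\in\iota(\bH_Y)$. Its degree $m\delta-\alpha_i$ is the class of $\mathscr O_{C_i}(m-1)$.
\end{proof}

\appendix

\section{Construction of the symmetries}\label{s:appendix}

Here we prove Proposition~\ref{prop:lusztig} by Lusztig's method. Let $\mathbf S\simeq U_q(\mathfrak{sl}_2)$ be generated by $E$, $F$ and $K^{\pm1}$. Call a $\bU$-module \emph{integrable} if it is a sum of finite-dimensional $\mathbf S$-modules of type one.

Lusztig's operator acts on every integrable module. Conjugation by it sends $E$ to $-FK$, $F$ to $-K^{-1}E$, and $K_j$ to $K_jK^{-(\alpha_i,\alpha_j)}$. If $x$ is extremal of weight $-a$, it sends $x$ to $D'^{\,a}x/[a]_q!$, and $\Omega(x)$ to the image of this element under $\Omega$. Similar formulas hold for the inverse operator. This is \cite[Chapter~8]{Jan96} or \cite[\S37.2]{Lus93}. There $x$ is a Chevalley generator, but the proofs use only the three properties defining an extremal element.

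\begin{proof}[Proof of Proposition~\ref{prop:lusztig}]
For $j\ne i$, the element $e_{j,n}$ is extremal, by Lemma~\ref{lem:interpolation} and the inclusion $DW\subset W$. The element $p_{j,r}$ commutes with $\mathbf S$. The algebra $\mathbf L$ is a quotient of $U_q(L\mathfrak{sl}_2)$. By its Drinfeld--Jimbo presentation \cite{Bec94}, it is generated by $\mathbf S$, the extremal element $f_{i,1}K^{-1}$, and $\Omega(f_{i,1}K^{-1})$.

So $\bU$ is generated by $\mathbf S$, the $K_j^{\pm1}$, extremal elements, and their images under $\Omega$. The formulas recalled above therefore define an automorphism $T$ satisfying (1) and (2), provided that $\bU$ acts faithfully on the sum of its integrable modules. We now check this.

By Proposition~\ref{prop:HN}, $\bH$ is free on either side over the subalgebra generated by the $e_{i,n}$. To see this in a bounded range of degrees, take $\theta(\alpha_i)=\pm1$ and $\mp\theta(\alpha_j)\gg0$ for $j\ne i$. That subalgebra is $U_q^+(L\mathfrak{sl}_2)$, which is a domain. Hence $\bH$ is graded and torsion-free over $\F[E]$ on either side, and so it is free. Passing to the associated graded algebra of \S\ref{ss:double}, we see that $\bU$ is free as a right $\mathbf S$-module.

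If $V$ is a finite-dimensional $\mathbf S$-module of type one, then $\bU\otimes_{\mathbf S}V$ is integrable, by the Serre relations for the generators above. The algebra $\mathbf S$ acts faithfully on the sum of all such $V$. By freeness, $\bU$ acts faithfully on the sum of the induced modules.

It remains to prove (3), which can be done in $U_q(L\mathfrak{sl}_2)$. By the triangular decomposition, $T(g_{i,r})\in u+e_i\mathbf Lf_i$ for a polynomial $u$ in $K^{\pm1}$ and the $g_{i,s}$.

For each scalar $a\ne0$ there is a two-dimensional module on whose lowest and highest vectors $g_{i,r}$ acts by $-a^r$ and $q^{-2r}a^r$. On the lowest and highest vectors of a tensor product of such modules, these eigenvalues add \cite{CP91}. Lusztig's operator maps the highest vector to a multiple of the lowest one. Hence $u$ and $-q^{-2r}g_{i,r}$ have the same eigenvalue on the lowest vector. The resulting characters
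\[
K\mapsto q^{-l}\ ,\qquad g_{i,s}\mapsto-(a_1^s+\dots+a_l^s)
\]
are Zariski dense. So $u=-q^{-2r}g_{i,r}$.
\end{proof}

\begin{thebibliography}{DPSSV26}

\bibitem[BKT14]{BKT14} P.~Baumann, J.~Kamnitzer, and P.~Tingley, \textit{Affine Mirkovi\'c--Vilonen polytopes}, Publ. Math. IH\'ES \textbf{120} (2014), 113--205.

\bibitem[Bec94]{Bec94} J.~Beck, \textit{Braid group action and quantum affine algebras}, Comm. Math. Phys. \textbf{165} (1994), 555--568.

\bibitem[BIRS09]{BIRS09} A.~B. Buan, O.~Iyama, I.~Reiten, and J.~Scott, \textit{Cluster structures for 2-Calabi--Yau categories and unipotent groups}, Compos. Math. \textbf{145} (2009), 1035--1079.

\bibitem[CP91]{CP91} V.~Chari and A.~Pressley, \textit{Quantum affine algebras}, Comm. Math. Phys. \textbf{142} (1991), 261--283.

\bibitem[Cra10]{Cra10} T.~Cramer, \textit{Double Hall algebras and derived equivalences}, Adv. Math. \textbf{224} (2010), 1097--1120.

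\bibitem[DPS20]{DPS20} D.-E. Diaconescu, M.~Porta, and F.~Sala, \textit{McKay correspondence, cohomological Hall algebras and categorification}, arXiv:2004.13685.

\bibitem[DPSSV26]{DPSSV26} D.-E. Diaconescu, M.~Porta, F.~Sala, O.~Schiffmann, and \'E.~Vasserot, \textit{Cohomological Hall algebras of one-dimensional sheaves on surfaces and Yangians}, arXiv:2603.03386.

\bibitem[DK00]{DK00} J.~Ding and S.~Khoroshkin, \textit{Weyl group extension of quantized current algebras}, Transform. Groups \textbf{5} (2000), 35--59.

\bibitem[FJMM16]{FJMM16} B.~Feigin, M.~Jimbo, T.~Miwa, and E.~Mukhin, \textit{Branching rules for quantum toroidal $\mathfrak{gl}_n$}, Adv. Math. \textbf{300} (2016), 229--274.

\bibitem[GKV95]{GKV95} V.~Ginzburg, M.~Kapranov, and \'E.~Vasserot, \textit{Langlands reciprocity for algebraic surfaces}, Math. Res. Lett. \textbf{2} (1995), 147--160.

\bibitem[HLS20]{HLS20} D.~Halpern-Leistner and S.~Sam, \textit{Combinatorial constructions of derived equivalences}, J. Amer. Math. Soc. \textbf{33} (2020), 735--773.

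\bibitem[Jan96]{Jan96} J.~C. Jantzen, \textit{Lectures on quantum groups}, Graduate Studies in Mathematics 6, Amer. Math. Soc., 1996.

\bibitem[Lan26]{Lan26} Y.~Lan, \textit{Associated graded modules of mixed Hodge modules on quivers and preprojective K-theoretic Hall algebra}, arXiv:2607.03767.

\bibitem[Lau23]{Lau23} D.~Laurie, \textit{Automorphisms of quantum toroidal algebras from an action of the extended double affine braid group}, arXiv:2304.06773.

\bibitem[Lus93]{Lus93} G.~Lusztig, \textit{Introduction to quantum groups}, Progress in Mathematics 110, Birkh\"auser, 1993.

\bibitem[Mik99]{Mik99} K.~Miki, \textit{Toroidal braid group action and an automorphism of toroidal algebra $U_q(\mathfrak{sl}_{n+1,\mathrm{tor}})$ $(n\ge2)$}, Lett. Math. Phys. \textbf{47} (1999), 365--378.

\bibitem[MZ19]{MZ19} E.~Mounzer and R.~Zegers, \textit{On double quantum affinization: 1. Type $\mathfrak a_1$}, arXiv:1903.00418.

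\bibitem[Nak07]{Nak07} H.~Nakajima, \textit{Sheaves on ALE spaces and quiver varieties}, Mosc. Math. J. \textbf{7} (2007), 699--722.

\bibitem[Neg20]{Neg20} A.~Negu\c t, \textit{Quantum toroidal and shuffle algebras}, Adv. Math. \textbf{372} (2020), 107288.

\bibitem[Neg21]{Neg21} A.~Negu\c t, \textit{Shuffle algebras for quivers and wheel conditions}, arXiv:2108.08779.

\bibitem[Neg22]{Neg22} A.~Negu\c t, \textit{Quantum loop groups for arbitrary quivers}, arXiv:2209.09089.

\bibitem[NSS21]{NSS21} A.~Negu\c t, F.~Sala, and O.~Schiffmann, \textit{Shuffle algebras for quivers as quantum groups}, arXiv:2111.00249.

\bibitem[Pad21]{Pad21} T.~P\u adurariu, \textit{Categorical and K-theoretic Hall algebras for quivers with potential}, arXiv:2107.13642.

\bibitem[PS22]{PS22} M.~Porta and F.~Sala, \textit{Two-dimensional categorified Hall algebras}, J. Eur. Math. Soc. (2022), DOI: 10.4171/JEMS/1303.

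\bibitem[SSS25]{SSS25} F.~Sala, O.~Schiffmann, and P.~Shimpi, \textit{Kleinian orbifolds, cohomological Hall algebras, and Yangians}, arXiv:2511.08576.

\bibitem[SY13]{SY13} Y.~Sekiya and K.~Yamaura, \textit{Tilting theoretical approach to moduli spaces over preprojective algebras}, Algebr. Represent. Theory \textbf{16} (2013), 1733--1786.

\bibitem[VV20]{VV20} M.~Varagnolo and \'E.~Vasserot, \textit{K-theoretic Hall algebras, quantum groups and super quantum groups}, arXiv:2011.01203.

\bibitem[Zha19]{Zha19} Y.~Zhao, \textit{The Feigin--Odesskii wheel conditions and sheaves on surfaces}, arXiv:1909.07870.

\end{thebibliography}
\end{document}
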